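\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title[Unfolding and generic families]{Mean curvature flows with cylindrical singularities: unfolding and generic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

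\begin{document}
\begin{abstract}
We study the first degenerate singularities of a mean curvature flow whose singularities are cylindrical. We show, with no type-I assumption, that a singularity modeled by $S^{n-k}\times\R^k$ with $\ell$ nondegenerate directions is a limit of nondegenerate singularities of every type between $\ell$ and $k$. We also prove a transversality theorem for families of initial hypersurfaces. In a generic $d$-parameter family, the flows with a degenerate singularity form a set of $\sigma$-finite $(d-1)$-dimensional measure, and a first degeneration with $j$ degenerate directions has codimension at least $j(j+1)/2$.
\end{abstract}
\maketitle

\section{Introduction}

A mean curvature flow (MCF) is a family of hypersurfaces $M_t\subset\R^{n+1}$ whose normal velocity is the mean curvature vector. In this paper $n\ge2$. Flows start at $t=0$ from a smooth closed embedded hypersurface, and are continued through singularities as unit-regular cyclic integral Brakke flows.

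Nondegenerate cylindrical singularities behave like Morse critical points: they are isolated and stable, and the flow passes through them by a surgery \cite{SX1,SX2,SWX,CDS}. We ask whether the analogy extends to degenerate singularities. A degenerate critical point of a function unfolds into Morse points of every index compatible with its Hessian, and a $j$-dimensional kernel is a condition of codimension $j(j+1)/2$. We prove counterparts of both facts for MCF.

We first recall what nondegeneracy means. For $0\le k<n$ put $m=n-k$ and $\varrho=\sqrt{2m}$, write $X=(x,y)\in\R^{m+1}\times\R^k$, and let $\cC_{n,k}=S^m(\varrho)\times\R^k$. A singular point $(p,T)$ is \emph{cylindrical of type $k$} if its tangent flow is a rotation of the shrinking $\cC_{n,k}$, with multiplicity one. Spheres are included as type $0$. Sobolev norms on $\cC_{n,k}$ carry the weight $e^{-|X|^2/4}$.

\begin{theorem}[Sun--Xue \cite{SX1}; see {\cite[Theorem 1.1]{SX2}}]\label{ThmNF}
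Suppose that $e^{\tau/2}(M_{T-e^{-\tau}}-p)$ converges to $\cC_{n,k}$, $k\ge1$. There are $K>0$ and an orthogonal splitting $\R^k=I\oplus E$ such that, for large $\tau$, this hypersurface is in $B_{K\sqrt\tau}$ the graph of a function $f$ over $\cC_{n,k}$. With $q=\frac\varrho4(|y_I|^2-2\dim I)$ and any $\vartheta\in(0,1)$, we have on this ball
\[
\Big\|f-\frac q\tau\Big\|_{H^1}\le C\tau^{-1-\vartheta},\qquad
\Big\|f-\varrho\Big(\sqrt{1+\tfrac{2q}{\varrho\tau}}-1\Big)\Big\|_{C^1}\le C\tau^{-\vartheta}.
\]
\end{theorem}

\begin{definition}
The \emph{rank} of the singular point is $\dim I$ and its \emph{corank} is $\dim E$; both are zero if $k=0$. It is \emph{nondegenerate} if its corank is zero, and \emph{degenerate} otherwise. A time $T$ is \emph{admissible} if all singular points before $T$ are cylindrical and nondegenerate, and all singular points at time $T$ are cylindrical.
\end{definition}

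Mean convex flows have only cylindrical singularities \cite{Wh}, as do flows of embedded spheres in $\R^3$ \cite{BK,Br}. For such a flow, every time up to and including the first degenerate time is admissible. Our first result is the following.

\begin{theorem}[Unfolding of a cylindrical singularity]\label{ThmUnfold}
Let $T$ be admissible and let $(p,T)$ be a singular point of type $k$ and rank $\ell$. For every integer $k'$ with $\ell\le k'\le k$, there are hypersurfaces $M_0^i\to M_0$ in $C^\infty$ whose flows have nondegenerate singular points of type $k'$ converging to $(p,T)$.
\end{theorem}

Sun and Xue \cite[Theorem 1.6]{SX2} proved the case $k'=k$ at the first singular time under a type-I assumption, which they expected to be unnecessary. Their argument uses the type-I bound on the whole hypersurface \cite[Lemma 4.1]{SX2}. Theorem \ref{ThmUnfold} needs no curvature bound; it asks instead that the other singular points at time $T$ be cylindrical. For the peanut solutions, the two alternatives $k'=0,1$ were obtained by Angenent, Daskalopoulos and Sesum \cite{ADS}.

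\subsection{Generic families}
Sz\'ekelyhidi \cite{Sz1,Sz2} showed that degenerate singularities can be perturbed away at the first singular time. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite[Theorem 1]{DHS} then proved that a flow with only cylindrical singularities can be perturbed so that all its singularities are nondegenerate. These theorems do not prescribe the type of the new singularities. In \cite{DHS} the authors ask what can be said about generic families of flows. Our second result addresses this question.

Let $F_s:\Sigma\to\R^{n+1}$, $s\in[0,1]^d$, be a smooth family of embeddings of a closed $n$-manifold, with unit normals $\nu_s$. Fix smooth functions $\phi_1,\phi_2,\dots$ on $\Sigma$, bounded by $1$, whose span is dense in $C^0(\Sigma)$. Fix a summable sequence $\eps_l>0$ with $\sum\eps_l\|\phi_l\|_{C^r}<\infty$ for all $r$, so small that
\[
M_0^{s,\xi}=\Big(F_s+\sum_l\xi_l\phi_l\,\nu_s\Big)(\Sigma),\qquad \xi\in\Xi:=\prod_l[-\eps_l,\eps_l],
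\]
is always embedded. Give $\Xi$ the product of the uniform probability measures.

\begin{theorem}[Transversality]\label{ThmFamily}
Almost every $\xi$ has the following property. Let $N\ge1$ and $j_1,\dots,j_N\ge0$, and put
\[
c=N-1+\sum_{\alpha=1}^N\frac{j_\alpha(j_\alpha+1)}2 .
\]
Consider the set of $s$ for which the flow of $M_0^{s,\xi}$ has, at some admissible time, $N$ distinct singular points of coranks $j_1,\dots,j_N$. This set has $\sigma$-finite $\cH^{d-c}$-measure if $c\le d$, and is empty if $c>d$.
\end{theorem}

\begin{corollary}\label{CorFamily}
Suppose that the flows of all $F_s(\Sigma)$ have only cylindrical singularities, and that the $\eps_l$ are small enough. Then the following hold for almost every $\xi$.
\begin{enumerate}
\item Outside a set of parameters $s$ of $\sigma$-finite $\cH^{d-1}$-measure, the flow has finitely many singular points, all nondegenerate.
\item If $d=1$, only countably many flows have a degenerate singularity. At its first degenerate time, each of them has exactly one singular point, of corank one.
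\item Every flow of the family has at most $d+1$ singular points at each time up to and including its first degenerate time.
\end{enumerate}
The exponent $d-1$ in (1) is optimal.
\end{corollary}

The case $d=0$ is the theorem of \cite{DHS}, and we use their backward uniqueness theorem to reach times after the first singular time. By (3), an infinite first singular set, such as that of the marriage ring, does not occur in a generic family with any finite number of parameters.

Two questions are left open. We do not treat times after the first degenerate time, which seems to require backward uniqueness through degenerate singularities. Also, the number $c$ is the codimension known for smooth functions, but we prove its optimality only for a single point of corank one.

\subsection{Outline of the proof}
Near a cylindrical singularity the flow is described by its arrival time $u$ \cite{BL}. We measure the difference of two flows by the supremum of $v-u$ on balls, singular points included. A doubling of variables shows that this difference cannot concentrate on the axis of the cylinder. This replaces the type-I bound, and it lets us approximate differences by polynomials through blow-up arguments in the manner of Simon \cite{Si}. A different estimate for differences of flows is the leading mode condition of \cite{BL}.

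Applied to the derivatives $\pr_eu$, the approximation gives a criterion that detects a nondegenerate singularity, and its type, at a single scale. A shooting argument, of the kind used in \cite{AV,SX2}, arranges the criterion and proves Theorem \ref{ThmUnfold}. For Theorem \ref{ThmFamily}, we show that two singularities with the same normal form can differ, to leading order, only in the quadratic modes of the nondegenerate directions. Each of the remaining low modes then imposes one condition on the initial hypersurface.

\subsection*{Organization of the paper}
Section \ref{SPre} collects known results. Section \ref{SDiff} estimates differences of flows, and Section \ref{SStab} proves the criterion for nondegeneracy. Section \ref{SInit} constructs the initial perturbations. The main theorems are proved in Sections \ref{SDense} and \ref{SFam}.

\section{Preliminaries}\label{SPre}

We write $\|w\|_r=\sup_{B_r}|w|$. A time is \emph{regular} if the flow has no singular point at that time. All flows below have uniformly bounded entropy.

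\subsection{The arrival time}
Suppose that all singular points of $M_t$ with $t\le T$ are cylindrical, and that $M_0^i\to M_0$ smoothly. The first two facts below follow from Bamler--Lai \cite[Theorems 1.11, 1.15, Corollary 1.16]{BL} and Hershkovits--White \cite{HW}; see also \cite[Sections 1, 2]{DHS}.

\smallskip
\textbf{(A1)} For some $h>0$, the flow on $[0,T+h]$ is determined by $M_0$. On this interval $M_t$ and, for large $i$, $M_t^i$ have only cylindrical singularities, and $M^i_t\to M_t$, smoothly on the regular part.

\smallskip
\textbf{(A2)} For $t_*\le T$, the singular set at time $t_*$ has a neighborhood $O\subset\R^{n+1}$ with a continuous function $u$ such that $M_t\cap O=\{u=t\}$ for $t$ in an interval around $u(O)$. The same holds for $M_t^i$, with $u_i\to u$. At regular points $u$ is smooth, $|\nabla u|=1/|H|$, and
\begin{equation}\label{EqArrival}
\tr_{(\nabla u)^\perp}\nabla^2u=-1 .
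\end{equation}
The canonical neighborhoods bound $|A|/|H|$, $|\nabla H|/H^2$ and $|\pr_tH|/|H|^3$. Hence $u\in C^{1,1}$ with $|\nabla^2u|\le\Lambda$ for a dimensional $\Lambda\ge1$, and the singular points are the critical points of $u$. At a critical point $p$ of type $k$, the functions $r^{-2}(u(p+r\,\cdot)-u(p))$ converge in $C^1_{\rm loc}$, as $r\to0$, to a rotation of
\[
U_k(X)=-|x|^2/2m
\]
by \cite{CM1,CM2}. We call the rotations of $U_k$ \emph{cylinders} of type $k$.

\smallskip
We say that $u$ is \emph{$\eps$-cylindrical at scale $r$} if $\|r^{-2}u(r\,\cdot)-U\|_{1/\eps}\le\eps$ for a cylinder $U$. For $\eps\le\eps_0(n)$ this determines the type of $U$. After decreasing $\eps_0$, the rigidity and uniqueness of cylindrical blow-downs \cite{CIM,CM1} and the classification \cite[Theorems 1.2--1.4]{BL} give the next fact.

\smallskip
\textbf{(A3)} Let $U:\R^{n+1}\to\R$ be a limit of rescalings of functions as in (A2), with $U(0)=0$ and $\nabla U(0)=0$. Suppose that $U$ is $\eps_0$-cylindrical of type $k$ at all scales $r\ge1$. Then $U$ is either a cylinder of type $k$ or an \emph{oval}. The latter means that $U(x,y)=U_0(x)$ for a splitting $\R^{n+1-k'}\times\R^{k'}$ with $k'<k$, where $U_0$ is the arrival time of a compact convex ancient flow. The function $U_0$ is concave by Hamilton's Harnack inequality \cite{Ha}. By \cite{Hu} its only critical point is $0$, and this point is spherical.

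\smallskip
An \emph{arrival function} is a function as in (A2) or (A3), up to rigid motions, rescalings $r^{-2}u(r\,\cdot)$ and additive constants.

Nondegenerate singular points are isolated in spacetime \cite[Theorem 1.1]{SWX}. So if $T$ is admissible, there are finitely many singular points before any $t<T$. To pass through them we use the following theorem.

\begin{theorem}[{\cite[Theorem 3]{DHS}}]\label{ThmBU}
Suppose that a compact flow has only nondegenerate cylindrical singularities at time $t_*$ and is smooth on $(t_*,t_1]$. Let $\psi$ solve $(\pr_t+\Delta+|A|^2-H^2)\psi=0$ on $(t_*,t_1]$. If $\psi\to0$ locally smoothly away from the singular set as $t\downarrow t_*$, then $\psi\equiv0$.
\end{theorem}

Spherical singularities play no role here, since they are components that disappear.

\subsection{Eigenfunctions and Jacobi fields}
A \emph{Jacobi field} is a solution of $\pr_t\varphi=\Delta\varphi+|A|^2\varphi$ on the regular part of the flow. Where there is an arrival function $u$, a normal displacement $\varphi$ changes $u$ by $w=\varphi/H$ to first order, and the equation becomes
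\[
\cL w:=\pr_tw-\Delta w-2\langle\nabla\log|H|,\nabla w\rangle=0 .
\]
We call $w$ a Jacobi field of $u$.

Let $L=\Delta-\frac12\langle y,\nabla\rangle+1$ on $\cC_{n,k}$. The product of a Hermite polynomial of degree $a$ and a spherical harmonic of degree $b$ is an eigenfunction of $L$ with eigenvalue $1-\lambda/2$, where $\lambda=a+b(b+m-1)/m$. We call $\lambda$ its \emph{degree}. The lowest degrees are $0,1,2$, and all others are at least $2+2/n$. The eigenfunctions of degree at most $1$, respectively $2$, are the restrictions of the polynomials in
\[
\cP_1=\{\text{affine functions}\},\qquad
\cP_2=\cP_1\oplus\operatorname{span}\{x_by_a,\ y_ay_{a'}-\delta_{aa'}|x|^2/m\}.
\]
These polynomials are Jacobi fields of $U_k$. We fix the exponents
\[
\gamma_1=7/4,\qquad \gamma_2=2+1/(2n).
\]

\begin{lemma}\label{LmLiouville}
Let $W$ be a Jacobi field of $U_k$ on $\{x\ne0\}$. If $|W|\le C(1+|X|)^{\gamma_\lambda}$ with $\lambda\in\{1,2\}$, then $W\in\cP_\lambda$. If $W$ is bounded, it is constant.
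\end{lemma}
\begin{proof}
The function $W(e^{-\tau/2}\,\cdot)$ on $\cC_{n,k}$ solves $\pr_\tau=L-1$ for all $\tau\in\R$. Its component of degree $\mu$ is therefore $e^{-\mu\tau/2}$ times a fixed eigenfunction. Letting $\tau\to-\infty$ shows that this component vanishes when $\mu$ exceeds the growth exponent.
\end{proof}

\subsection{The normal form}
Put $R(\tau)=\sqrt{5\log\tau}$. Let $u$ be an arrival function with $u(0)=0$ and tangent cylinder $U_k$ at $0$. We call $u$ \emph{$\tau_*$-normal}, with splitting $I\oplus E$, if for all $\tau\ge\tau_*$ the set $e^{\tau/2}\{u=-e^{-\tau}\}$ contains the graph of a function $f=f_u$ over $\cC_{n,k}\cap\{|y|\le R(\tau)+3\}$ with
\begin{equation}\label{EqNF}
\|f-q/\tau\|_{C^2}\le\tau^{-5/4}.
\end{equation}
Every cylindrical singular point is $\tau_*$-normal for some $\tau_*$, in suitable coordinates. For $k=0$ the convergence is exponential \cite{Hu}. For $k\ge1$ we use Theorem \ref{ThmNF}, which is local and applies at later singular times as in \cite{SWX,DHS}. With $\vartheta=9/10$, it bounds the unweighted $L^2$-norm of $f-q/\tau$ on unit balls in this region by $\tau^{-19/10+5/8+o(1)}$. The $C^1$-bound and interior estimates bound all derivatives of $f$. Since $19/10-5/8>5/4$, interpolation gives \eqref{EqNF}.

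For $\tau_*$-normal functions defined on a fixed ball, $r^{-2}u(r\,\cdot)\to U_k$ as $r\to0$, uniformly in $u$. Indeed, any subsequential limit agrees with $U_k$ on $\{x\neq0\}$.

\section{Analysis of the difference}\label{SDiff}

\subsection{A comparison principle}
For $\sigma>0$ let $u_\sigma(X)=\min\{u(Y):|Y-X|\le\sigma\}$. The next lemma is a form of the inf-convolution argument from the theory of viscosity solutions. The gain produced by the convolution allows us to insert a spatial cutoff $\psi$, even where the curvature is unbounded.

\begin{lemma}\label{LmComp}
Let $u,v$ be arrival functions. Let $\psi$ and $G$ be $C^2$ functions with $|\nabla\psi|\le a$, $|\nabla^2\psi|\le b$ and $G'>1+nb$. If $\sigma>0$ and $\sigma\ge4n\Lambda a$, then $v-G(u_\sigma)-\psi$ has no local maximum.
\end{lemma}
\begin{proof}
Suppose that $X_0$ is a local maximum, and let $Y_0$ realize $u_\sigma(X_0)$. By its Taylor expansion, $u$ cannot attain its minimum over a closed ball at a critical point. So $p=\nabla u(Y_0)\ne0$ and $X_0-Y_0=\sigma p/|p|$. The function $v(X)-G(u(Y))-\psi(X)$ has a local maximum at $(X_0,Y_0)$ under the constraint $|X-Y|=\sigma$. Put $g=G'(u(Y_0))$. The Lagrange multiplier is $\lambda=g|p|/\sigma$, and $\nabla v(X_0)=gp+\nabla\psi(X_0)$.

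Varying $Y$ alone gives $-g\nabla^2u\le\lambda$ on $p^\perp$. By \eqref{EqArrival}, $\lambda\ge g/n\geq 1/n$. Hence $g|p|=\lambda\sigma>a$, so $X_0$ is a regular point of $v$. The directions of $\nabla v(X_0)$ and $p$ differ by at most $2a/(\lambda\sigma)$, and therefore
\[
\tr_{p^\perp}\nabla^2v(X_0)\ge-1-4\Lambda a/(\lambda\sigma).
\]
For $\xi,\eta\perp p$, the second order condition reads
\[
\nabla^2v(\xi,\xi)-\nabla^2\psi(\xi,\xi)-g\nabla^2u(\eta,\eta)-\lambda|\xi-\eta|^2\le0 .
\]
Take $\eta=(1+t)\xi$ with $t=1/(n\lambda)$, and sum over an orthonormal basis of $p^\perp$. Since $g(1+t)^2-n\lambda t^2\ge g+1/(n\lambda)$, we get
\[
(g-1-nb)+\frac1\lambda\Big(\frac1n-\frac{4\Lambda a}\sigma\Big)\le0 ,
\]
which is a contradiction.
\end{proof}

Take $\psi=0$ and $G(t)=(1+\mu)t+\mu/(t_1-t)$, let $\sigma\to0$, and then let $\mu\to0$. For an open set $\Omega$ compactly contained in the domains of $u$ and $v$, we obtain
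\begin{equation}\label{EqMax}
\sup_{\Omega\cap\{u<t_1\}}(v-u)\le\sup_{\pr\Omega\cap\{u<t_1\}}(v-u).
\end{equation}

\subsection{Linearization}
A \emph{variation} of an arrival function $u$ is a constant multiple of one of the following:
\begin{enumerate}
\item[(a)] a difference $v-u$, where $v$ is an arrival function;
\item[(b)] a derivative $\pr_eu$;
\item[(c)] if $u$ is an oval, a Jacobi field of $u$ that is bounded on bounded sets.
\end{enumerate}
In case (a), whenever we assume that $u$ converges to a model or is close to one, we assume the same of $v$, with the same model. In case (c), suprema are taken over regular points.

\begin{proposition}\label{PropLin}
Let $U$ be a cylinder or an oval, with critical set $\{x=0\}$. Suppose that $u_i\to U$ locally uniformly on an open set $\Omega$, and that $w_i$ are locally uniformly bounded variations of $u_i$. Then a subsequence converges smoothly on $\Omega\cap\{x\ne0\}$ to a Jacobi field $W$ of $U$. If $W$ extends continuously to $\Omega$, the convergence is locally uniform on $\Omega$.
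\end{proposition}
\begin{proof}
The first assertion follows from interior parabolic estimates. For the second, consider the tube $\Omega_\rho=\{|x|\le\rho,\ |y-y_0|\le\sqrt\rho\}$, and let $B$ bound $|w_i|$ there. It suffices to show, for small $\rho$ and large $i$, that
\begin{equation}\label{EqTube}
\pm w_i(x,y_0)\le\max_{\Omega_\rho\cap\{|x|=\rho\}}(\pm w_i)+CB\sqrt\rho\qquad(|x|\le\rho),
\end{equation}
locally uniformly in $y_0$. For large $i$ we have $|u_i|\le C\rho^2$ and $|\nabla u_i|\le C\rho$ near $\Omega_\rho$.

In case (a) let $\delta=\sup_{\Omega_\rho}|v_i-u_i|$, which tends to zero; we may assume that it is positive. Put
\[
\psi=2\delta|y-y_0|^2/\rho,\qquad\sigma=16n\Lambda\delta/\sqrt\rho,\qquad\mu=8n\delta/\rho .
\]
By Lemma \ref{LmComp}, $v_i-(1+\mu)(u_i)_\sigma-\psi$ attains its maximum over $\Omega_\rho$ on the boundary. This function differs from $v_i-u_i-\psi$ by at most $C\delta\sqrt\rho$. On the part of the boundary where $|y-y_0|=\sqrt\rho$, we have $v_i-u_i-\psi\le-\delta\le\min_{\Omega_\rho}(v_i-u_i)$. This proves \eqref{EqTube} for one sign, and exchanging $u_i$ and $v_i$ gives the other. Case (b) follows, since $\pr_eu$ is a locally uniform limit of difference quotients.

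In case (c) take $H>0$. Then
\[
\cL u_i=1,\qquad \cL|\nabla u_i|=-|A|^2/H\le-H/n,\qquad |\nabla\log H|\le\Lambda H .
\]
Define $\psi,\sigma,\mu$ as above with $\delta=B$. It follows that $\cL(\psi+\mu u_i-\sigma|\nabla u_i|)>0$ on the regular part of $\Omega_\rho$. The maximum principle on $\Omega_\rho\cap\{u_i\le t\}$, for each $t<0$, gives \eqref{EqTube} as before.
\end{proof}

Combining this with Lemma \ref{LmLiouville} gives the next statement; part (2) follows from part (1) by contradiction.

\begin{corollary}\label{CorPoly}
Let $\lambda\in\{1,2\}$ and $C_0>0$.
\begin{enumerate}
\item Suppose that $u_i\to U_k$ locally uniformly on $\R^{n+1}$, and that variations $w_i$ satisfy $\|w_i\|_\rho\le C_0\rho^{\gamma_\lambda}$ for $1\le\rho\le\rho_i$, where $\rho_i\to\infty$. Then a subsequence converges to some $P\in\cP_\lambda$, locally uniformly on $\R^{n+1}$ and smoothly on $\{x\ne0\}$.
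\item For every $\eta>0$ there is $\eps>0$ with the following property. If $\|u-U_k\|_{1/\eps}\le\eps$, and a variation $w$ satisfies $\|w\|_\rho\le C_0\rho^{\gamma_\lambda}$ for $1\le\rho\le1/\eps$, then $\|w-P\|_1\le\eta$ for some $P\in\cP_\lambda$.
\end{enumerate}
\end{corollary}

\subsection{Dominant scales}
Fix a small dimensional constant $\theta>0$ such that
\begin{equation}\label{EqTheta}
\|P\|_{\theta r}\ge8\theta^{\gamma_\lambda}\|P\|_r
\end{equation}
for all $r>0$ and all polynomials $P$ of degree at most $\lambda\in\{1,2\}$. Fix $\eps\le\eps_0$ as in Corollary \ref{CorPoly}(2), with $\eta=\theta^3$ and $C_0=\theta^{-3}$, and fix an integer $l_0$ with $\theta^{-l_0}\ge1/\eps$. For $\gamma=\gamma_\lambda$, we say that $w$ is \emph{$\gamma$-dominant at scale $r$} if
\[
\|w\|_r>0\quad\text{and}\quad\|w\|_{\theta^{-l}r}\le\theta^{-l\gamma}\|w\|_r\quad\text{for }1\le l\le l_0 .
\]

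\begin{lemma}\label{LmDom}
Let $w$ be a variation of $u$, and let $\gamma=\gamma_\lambda$.
\begin{enumerate}
\item If $\|w(r\,\cdot)-P\|_{\theta^{-l_0}}\le\frac14\|P\|_1$ for a polynomial $P\ne0$ of degree at most $\lambda$, then $w$ is $\gamma$-dominant at scale $r$.
\item Suppose that $u$ is $\eps$-cylindrical and $w$ is $\gamma$-dominant at scale $r$. Then $\|w(r\,\cdot)-P\|_1\le\theta^3\|w\|_r$ for a polynomial $P$ of degree at most $\lambda$. Moreover $\|w\|_{\theta r}\ge2\theta^\gamma\|w\|_r$, and $w$ is $\gamma$-dominant at scale $\theta r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{EqTheta}. In (2), the polynomial comes from Corollary \ref{CorPoly}(2). Then \eqref{EqTheta} gives $\|w\|_{\theta r}\ge(8\theta^\gamma(1-\theta^3)-\theta^3)\|w\|_r\ge2\theta^\gamma\|w\|_r$, and dominance at scale $\theta r$ follows.
\end{proof}

Suppose that $w$ is $\gamma$-dominant at scale $r_0$, and that $u$ is $\eps$-cylindrical at all scales in $[r_1,r_0]$. Iterating (2) gives dimensional constants $C$ and $\gamma^-<\gamma$ with
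\begin{equation}\label{EqDoubling}
\|w\|_\rho\le C(\rho/r)^{\gamma^-}\|w\|_r\qquad(r_1\le r\le\rho\le r_0).
\end{equation}

\subsection{Evolution of the low modes}
Let $u$ be $\tau_*$-normal. We consider two kinds of pairs $(w,\omega)$:
\begin{itemize}
\item $w=v-u$ and $\omega=f_v-f_u$, where $v$ is $\tau_*$-normal with the same splitting;
\item $w=\pr_eu$ and $\omega=e^{\tau/2}\pr_ef_u$, where $e\in\R^k$.
\end{itemize}
Let $\chi$ be a standard cutoff, equal to $1$ for $|y|\le R(\tau)$ and to $0$ for $|y|\ge R(\tau)+1$. Let $\Pi$ be the weighted $L^2$-projection onto $\cP_2|_{\cC_{n,k}}$. Put $Z(\tau)=\Pi(\chi\omega)=Z_0+Z_1+Z_2$, decomposed by degree, and denote its weighted $L^2$-norm by $|Z|$. Write $\Delta_S$ for the Laplacian of the sphere factor, and define operators on $\cP_2|_{\cC_{n,k}}$ by
\[
\cD Z=Z_0+\tfrac12Z_1,\qquad \cT Z=\Pi\Big(\frac q\varrho(Z+2\Delta_SZ)\Big).
\]
The operator $\cT$ annihilates $x_b$ and $x_by_a$, and it preserves parity. Choose coordinates adapted to $I\oplus E$. On a Hermite monomial in $y$, the degree-preserving part of $\cT$ is multiplication by the degree of the monomial in the $I$-variables. Indeed, for the one-dimensional weight, multiplication by $(y^2-2)/4$ has diagonal entries $0,1,2$ on $1,\ y,\ y^2-2$. So this part of $\cT$ equals $2$ on
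\[
\cQ=\operatorname{span}\{y_ay_{a'}-2\delta_{aa'}:\ e_a,e_{a'}\in I\},
\]
and has eigenvalues $0$ or $1$ on the orthogonal complement. Write $Z=Z^{\cQ}+Z^\perp$ accordingly.

\begin{lemma}\label{LmODE}
Given $\tau_*$ and $r_0$, there is $\tau_1$ with the following property. Suppose that $w$ is defined on $B_{r_0}$, does not vanish identically there, and satisfies \eqref{EqDoubling} with $r_1=0$ and $\gamma\in\{\gamma_1,\gamma_2\}$. Then for $\tau\ge\tau_1$,
\[
|Z|\ge C^{-1}e^\tau\|w\|_{e^{-\tau/2}},\qquad
\big|Z'-\cD Z+\tau^{-1}\cT Z\big|\le\frac{|Z|}{20\tau}.
\]
\end{lemma}
\begin{proof}
Consider any sequence of such pairs and of times $\tau\to\infty$. Put $r=e^{-\tau/2}$ and $\mathsf N=e^\tau\|w\|_r$. By \eqref{EqNF}, along and between the graphs the derivative of $u$ in the direction $x/|x|$ is $-(\varrho/m+o(1))r$. Hence $e^\tau w=(\varrho/m+o(1))\omega$ at corresponding points. By \eqref{EqDoubling} and interior estimates for the unrescaled flows,
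\[
|\omega|+|\nabla\omega|+|\nabla^2\omega|\le C(1+|y|)^3\mathsf N\qquad(|y|\le R(\tau)+1).
\]
By Corollary \ref{CorPoly}(1), a subsequence of $w(r\,\cdot)/\|w\|_r$ converges to some $P\in\cP_2$ with $\|P\|_1=1$. So $\omega/\mathsf N$, in $C^2_{\rm loc}$, and $Z/\mathsf N$ both converge to $(m/\varrho)P|_{\cC_{n,k}}$. This gives the first inequality.

The graph of a rescaled flow satisfies
\[
\pr_\tau f=Lf-\frac1{2\varrho}\big(f^2+4f\Delta_Sf+2|\nabla_Sf|^2\big)+\text{cubic},
\]
where the last term is a smooth function of $(f,\nabla f,\nabla^2f)$ vanishing to third order \cite[Proposition A.1]{SX1}. Subtracting or differentiating, and using \eqref{EqNF}, we obtain
\[
\pr_\tau\omega=L\omega-\frac q{\varrho\tau}(\omega+2\Delta_S\omega)+O(\tau^{-5/4})(1+|y|)^3\mathsf N .
\]
Multiply by $\chi$ and apply $\Pi$. Derivatives of $\chi$ contribute $O(R^Ce^{-R^2/4})\mathsf N=o(\mathsf N/\tau)$. By dominated convergence, the second term contributes $-\tau^{-1}\cT Z+o(\mathsf N/\tau)$. The second inequality follows.
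\end{proof}

We draw two consequences. An exponential decay estimate for the degenerate directions, similar to part (2) below, is due to Sz\'ekelyhidi \cite{Sz2}; see \cite[Section 2.1]{DHS}.

\begin{proposition}\label{PropGrad}
Let $u$ be $\tau_*$-normal, and put $\tau=-2\log r$.
\begin{enumerate}
\item If $e\in I$, then $\tau r^{-1}\pr_eu(rX)\to\langle e,X\rangle$ locally uniformly on $\R^{n+1}$ as $r\to0$.
\item If $e\in E$, then $\|\pr_eu\|_r=O(r^{\gamma_1})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $w=\pr_eu$, and suppose that $\theta^{-l\gamma_1}\|w\|_{\theta^l}$ is unbounded as $l\to\infty$. At a large index where this sequence exceeds all its earlier values, $w$ is $\gamma_1$-dominant. So \eqref{EqDoubling} holds at all small scales. By Corollary \ref{CorPoly}(1) and $w(0)=0$, the functions $w(r\,\cdot)/\|w\|_r$ subconverge locally uniformly to nonzero linear functions.

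If $0\neq e\in I$, then \eqref{EqNF} gives the convergence in (1) on compact subsets of $\{x\ne0\}$. So the previous paragraph applies, and comparing the two limits proves (1).

Let $e\in E$, and suppose that (2) fails. The limits are linear, so $|Z|\le2|Z_1|$ for large $\tau$. Lemma \ref{LmODE} gives $(\log|Z_1|)'\ge\frac12-\frac{11}{10\tau}$, and hence $|Z|\ge C^{-1}e^{\tau/2}\tau^{-11/10}$. But $\pr_eq=0$, so \eqref{EqNF} gives $|Z|\le Ce^{\tau/2}\tau^{-5/4}$. This is a contradiction.
\end{proof}

\begin{proposition}\label{PropCone}
In Lemma \ref{LmODE} let $w=v-u$. After increasing $\tau_1=\tau_1(\tau_*,r_0)$, we have $|Z^\perp|\le|Z^\cQ|$ for all $\tau\ge\tau_1$.
\end{proposition}
\begin{proof}
The terms of $\tau^{-1}\cT$ that involve $Z_0$ or $Z_1$ can be absorbed by Young's inequality. For large $\tau$, Lemma \ref{LmODE} thus gives
\begin{align*}
\tfrac12(|Z^\perp|^2)'&\ge\tfrac14|Z_0|^2-\tau^{-1}|Z^\perp|^2-\tfrac1{10}\tau^{-1}|Z|^2,\\
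\tfrac12(|Z^\cQ|^2)'&\le\tfrac14|Z_0|^2-2\tau^{-1}|Z^\cQ|^2+\tfrac1{10}\tau^{-1}|Z|^2 .
\end{align*}
So $|Z^\perp|^2-|Z^\cQ|^2$ has positive derivative wherever it vanishes. If it is positive at one time, it stays positive. The first inequality then gives $|Z^\perp|\ge C^{-1}\tau^{-6/5}$. But $u$ and $v$ have the same $q$, so \eqref{EqNF} gives $|Z|\le C\tau^{-5/4}$, a contradiction.
\end{proof}

\section{Stability of nondegenerate singularities}\label{SStab}

In this section we show that a nondegenerate singularity and its type can be read off at one scale, however small the Hessian is at that scale. The type may drop at smaller scales, so we first study ovals.

\begin{lemma}\label{LmOval}
Let $U=U_0(x)$ be an oval, and put $G_0(x,y)=(\nabla U_0(x),y)$. Every Jacobi field $W$ of $U$ that is bounded on bounded sets and satisfies $\|W\|_\rho=o(\rho^{\gamma_1})$ as $\rho\to\infty$ is a linear combination of $1$ and the components of $G_0$.
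\end{lemma}
\begin{proof}
These $n+2$ functions are linearly independent Jacobi fields of at most linear growth. So it suffices to bound the dimension of the space of such $W$ by $n+2$. Fix $R_0=\theta^{-l_1}$ such that $U$ is $\eps$-cylindrical at all scales $r\ge R_0$. Let $W\ne0$. The sequence $\theta^{l\gamma_1}\|W\|_{\theta^{-l}}$, $l\geq l_1$, tends to zero, and $W$ is $\gamma_1$-dominant at a scale where it is largest. By Lemma \ref{LmDom}(2), $W$ is dominant at scale $R_0$, and it is within $\theta^3\|W\|_{R_0}$ of an affine function on $B_{R_0}$. Since $\theta$ is small, the $L^2(B_{R_0})$-projection of $W$ onto $\cP_1$ is nonzero. This projection is therefore injective.
\end{proof}

\begin{proposition}\label{PropMorse}
Let $v_i$ be arrival functions converging locally uniformly on $\R^{n+1}$ to a cylinder of type $k$. Suppose that there are invertible symmetric matrices $A_i$ with $A_i^{-1}\nabla v_i(X)\to X$ locally uniformly. Then for large $i$, $v_i$ has a nondegenerate singular point $p_i$, with $p_i\to0$, whose type is the number of positive eigenvalues of $A_i$.
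\end{proposition}
\begin{proof}
By Brouwer's theorem there are critical points $p_i\to0$. We translate them to the origin and normalize $v_i(0)=0$. We show, by induction on $k$, that the origin is nondegenerate and has the stated type. We may pass to subsequences.

Let $A_i(\rho)$ be the average of $\nabla^2v_i$ over $B_\rho$. It is symmetric and continuous in $\rho$. By the divergence theorem $A_i^{-1}A_i(1)$ tends to the identity. So the segment from $A_i$ to $A_i(1)$ consists of invertible matrices, and these two matrices have the same signature.

Let $\rho_i$ be the supremum of the scales $\rho\le1$ at which $v_i$ is not $\eps$-cylindrical of type $k$, or $0$ if there are none. Then $\rho_i\to0$. For $e\ne0$ we have $\pr_ev_i=\langle A_ie,A_i^{-1}\nabla v_i\rangle$. By Lemma \ref{LmDom}(1), for large $i$ all these functions are $\gamma_1$-dominant at scale $1$, and hence at all scales $\theta^l>\rho_i$. They vanish at $0$, so Lemma \ref{LmDom}(2) shows that the average of $\nabla\pr_ev_i$ over $B_\rho$ is nonzero for $\theta^{l+1}\le\rho\le\theta^l$. Thus $A_i(\rho)$ is invertible for all positive $\rho\in[\rho_i,1]$, and its signature is constant there.

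\emph{Case 1: $\rho_i=0$.} The origin has type $k$. By \eqref{EqDoubling}, no $\pr_ev_i$ with $e\ne0$ is $O(r^{\gamma_1})$. So the origin is nondegenerate by Proposition \ref{PropGrad}(2). In coordinates adapted to its tangent cylinder, Proposition \ref{PropGrad}(1) gives
\[
\operatorname{diag}(-m\,\mathrm{Id}_x,\ \tau\,\mathrm{Id}_y)\,r^{-1}\nabla v_i(rX)\to X\qquad(r\to0).
\]
As above, $A_i(r)$ then has exactly $k$ positive eigenvalues for small $r$. Hence so does $A_i$.

\emph{Case 2: $\rho_i>0$.} Rescale so that $\rho_i$ becomes $1$, keeping the notation. Then $v_i$ converges to a function $U$ that is $\eps$-cylindrical of type $k$ at all scales $r\ge1$. By the choice of $\rho_i$, it is not a cylinder. By (A3) it is an oval with $k'<k$; in particular this case does not occur for $k=0$.

Let $\bar A(\rho)$ be the average of $\nabla G_0$ over $B_\rho$. It is invertible, because $U_0$ is concave and has a spherical critical point. By \eqref{EqDoubling}, Proposition \ref{PropLin} and Lemma \ref{LmOval}, any sequence $\pr_{e_i}v_i/\|\pr_{e_i}v_i\|_1$ subconverges locally uniformly to $\langle\zeta,G_0\rangle$ for some $\zeta\ne0$. The average gradient of this limit over $B_1$ is $\bar A(1)\zeta\ne0$. Now the components of $A_i(1)^{-1}\nabla v_i$ are directional derivatives of $v_i$ whose average gradients over $B_1$ are the coordinate vectors. So they are locally bounded, and
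\[
A_i(1)^{-1}\nabla v_i\to\bar A(1)^{-1}G_0\quad\text{locally uniformly}.
\]
Consequently $A_i(1)^{-1}A_i(\rho)\to\bar A(1)^{-1}\bar A(\rho)$, locally uniformly in $\rho\in(0,1]$. As $\rho\to0$, we have $\bar A(\rho)^{-1}G_0(\rho X)/\rho\to X$, and $\rho^{-2}U(\rho\,\cdot)$ converges to a cylinder of type $k'$. Choose $\sigma_i\to0$ slowly enough. Then $A_i(\rho)$ is invertible on $[\sigma_i,1]$, and the functions $\sigma_i^{-2}v_i(\sigma_i\,\cdot)$ satisfy the hypothesis with type $k'$ and matrices $A_i(\sigma_i)$. The induction hypothesis finishes the proof.
\end{proof}

\section{Constructing the initial perturbation}\label{SInit}

In this section $T$ is admissible, $M_0^i\to M_0$ smoothly, and $u,u_i$ are as in (A2).

\subsection{Lipschitz dependence}
Estimates like the next one were obtained with barriers in \cite{HW} and \cite[Proposition 14]{Sz1}.

\begin{lemma}\label{LmLip}
Let $t_*\le T$. There are $h,C>0$ and a neighborhood $O'\Subset O$ of the singular set at time $t_*$ such that the following hold for every regular time $t_0\in[t_*-h,t_*+h]$.
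\begin{enumerate}
\item Suppose that $M^i_{t_0}$ is the graph over $M_{t_0}$ of a function bounded by $\delta_i(1+|H|)$. Then for large $i$ and $t\in[t_0,t_*+h]$, we have $|u_i-u|\le C\delta_i$ on $O'\cap M_t$, and outside $O'$ the hypersurface $M^i_t$ is the graph over $M_t$ of a function bounded by $C\delta_i$.
\item If the flow is smooth on $[t_0,t_1]$, with $t_1\le t_*+h$, then a Jacobi field with $|\varphi|\le1+|H|$ at time $t_0$ satisfies $|\varphi|\le C(1+|H|)$ on $[t_0,t_1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose neighborhoods $O_1\Subset O_2\Subset O'\Subset O$ of the singular set. For $t$ near $t_*$, the flow is uniformly smooth outside $O_1$. There $M_t^i$ is the graph of a function $g$, which solves a linear uniformly parabolic equation with uniformly bounded coefficients. In $O\setminus O_1$ the quantities $|g|$ and $|u_i-u|$ are comparable.

Let $\alpha$ be the supremum of $|u_i-u|$ over the points of $O'$ with $u\ge t_0$ and $\min(u,u_i)\le t_*+h$. Let $\beta$ be the supremum of $|g|$ outside $O_2$, for $t\in[t_0,t_*+h]$. On $O'\cap M_{t_0}$ we have $|u_i-u|\le2\delta_i(1+|H|)/|H|\le C\delta_i$ for large $i$. Apply \eqref{EqMax} on $O'\cap\{u>t_0\}$, first to $u_i-u$ and then with the roles of $u$ and $u_i$ exchanged. This gives $\alpha\le C(\delta_i+\beta)$. The local maximum principle for $g$ gives $\beta\le C\delta_i+o(1)\alpha$, where $o(1)\to0$ as $h\to0$. For small $h$ the two inequalities prove (1). The proof of (2) is the same, with the maximum principle for $\cL$ in place of \eqref{EqMax}.
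\end{proof}

\subsection{Passing through nondegenerate singularities}
We write $M_0^i\sim\delta_i\varphi$ if $\delta_i\to0$ and $M_0^i$ is the graph over $M_0$ of a function $g_i$ with $g_i/\delta_i\to\varphi$ uniformly. We use the same notation at other regular times.

The next proposition is the controllability principle of Herrero--Vel\'azquez \cite{HV}, used for MCF in \cite{SX2,Sz1} and carried past nondegenerate singularities in \cite{DHS}. We deduce the form that we need from Theorem \ref{ThmBU}.

\begin{proposition}\label{PropDense}
For every regular time $t<T$ there is a bounded linear map $S_t:C^0(M_0)\to C^0(M_t)$, with dense range, such that $M_0^i\sim\delta_i\varphi$ implies $M_t^i\sim\delta_iS_t\varphi$.
\end{proposition}
\begin{proof}
On an interval where the flow is smooth, we use the solution operator of the Jacobi equation. Its range is dense by classical backward uniqueness for the adjoint equation, which is the equation in Theorem \ref{ThmBU}. There are finitely many singular times before $t$. So it suffices to construct the map from time $t_0$ to time $t_1$, where $t_*$ is the only singular time in $[t_0,t_1]\subset[t_*-h,t_*+h]$ and $t_0<t_*<t_1$.

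\emph{Construction.} By Lemma \ref{LmLip}(1), the graph functions divided by $\delta_i$ subconverge to a Jacobi field $\varphi$ on the regular part, with $\varphi/(1+|H|)$ bounded. Let $p$ be a singular point at time $t_*$. Then
\[
\lim_{r\to0}\ \limsup_{i\to\infty}\ \osc_{B_r(p)}\delta_i^{-1}(u_i-u)=0 .
\]
Indeed, along any diagonal sequence, the rescalings of these bounded variations subconverge locally uniformly to a constant, by Lemma \ref{LmLiouville} and Proposition \ref{PropLin}. Hence $\varphi/(1+|H|)$ extends continuously to the singular points.

Suppose that a linear combination $\varphi$ of such limits vanishes at time $t_0$. Then it vanishes before $t_*$. By continuity, $\sup_{M_t}|\varphi|/(1+|H|)\to0$ as $t\downarrow t_*$. By Lemma \ref{LmLip}(2), $\varphi$ vanishes at time $t_1$. So the limit is unique, and it depends linearly and boundedly on its value at time $t_0$.

\emph{Density.} Let $\mu$ be a signed measure on $M_{t_1}$ that annihilates all these limits. Let $\psi$ solve the adjoint equation on $(t_*,t_1)$ with final value $\mu$. Then $\int_{M_t}\varphi\psi=0$ for every limit $\varphi$. By duality, Lemma \ref{LmLip}(2) gives
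\begin{equation}\label{EqL1}
\int_{M_t}|\psi|(1+|H|)\le C\qquad(t_*<t<t_1).
\end{equation}
By interior estimates, $\psi$ extends smoothly to the regular part of $M_{t_*}$.

Let $\zeta$ be a smooth function with compact support in the regular part of the spacetime track. For $t'<t_*$, density on $[t_0,t']$ provides a limit $\varphi$ with $|\varphi-\zeta|\le t_*-t'$ on $M_{t'}$. We claim that
\[
\sup_{M_{t_*}}\frac{|\varphi-\zeta|}{1+|H|}\to0\qquad\text{as }t'\uparrow t_* .
\]
By Lemma \ref{LmLip}(2), $\varphi/(1+|H|)$ is uniformly bounded on $[t',t_*)$. So $\varphi-\zeta\to0$ uniformly on $[t',t_*]$ away from the singular points, by local parabolic estimates. In a small neighborhood of the singular points $\zeta=0$, and the maximum principle for $\varphi/H$ proves the claim.

Now let $t\downarrow t_*$ in the identity $\int_{M_t}\zeta\psi=\int_{M_t}(\zeta-\varphi)\psi$, using \eqref{EqL1} and the continuity of $\varphi/(1+|H|)$. Then let $t'\uparrow t_*$. We obtain $\int_{M_{t_*}}\zeta\psi=0$. So $\psi$ vanishes on the regular part of $M_{t_*}$. Theorem \ref{ThmBU} gives $\psi\equiv0$, and hence $\mu=0$.
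\end{proof}

\subsection{Prescribing the low modes}
Let $p_1,\dots,p_N$ be distinct singular points at time $T$. Let $\cP^\alpha$ be the space $\cP_2$ of the tangent cylinder at $p_\alpha$. Put $\cP=\bigoplus_\alpha\cP^\alpha$, with the norm $|P|=\max_\alpha\|P_\alpha\|_1$.

\begin{proposition}\label{PropJets}
Let $\mathcal G\subset C^\infty(M_0)$ be a subspace that is dense in $C^0(M_0)$, and let $\eta>0$. There are arbitrarily small $r>0$ and linear maps $\iota:\cP\to\mathcal G$ such that $M_0^i\sim\delta_i\iota(P)$ implies, for every $\alpha$,
\[
\limsup_{i\to\infty}\big\|\delta_i^{-1}(u_i-u)(p_\alpha+r\,\cdot)-P_\alpha\big\|_{1/\eta}\le\eta|P| .
\]
\end{proposition}
\begin{proof}
Fix $\rho>1/\eta$, a large number $R$, and a compactly supported cutoff $\zeta(y)$ equal to $1$ near $0$. Let $r\to0$ through values for which $t_0=T-\rho^2r^2$ is regular. Near $p_\alpha$, use adapted coordinates $X=(x,y)$ centered at $p_\alpha$ and rescaled by $r$. On the nearly cylindrical piece of $M_{t_0}$ there, put $\varphi_P=HP_\alpha(X)\zeta(y/R)$, and put $\varphi_P=0$ away from these pieces. By Proposition \ref{PropDense}, applied to a basis of $\cP$, we can choose $\iota$ with $|S_{t_0}\iota(P)-\varphi_P|\le r|P|$.

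Let $|P|=1$. By Lemma \ref{LmLip}(1), for large $i$ the variations $w_i=\delta_i^{-1}(u_i-u)$ are bounded near $p_\alpha$ on $\{u\ge t_0\}$, independently of $r$. Let $r\to0$ and $i\to\infty$ along a diagonal sequence, along which $P$ may vary and converge. The rescaled $w_i$ converge on $\{-\rho^2\le U_k<0\}$ to the bounded Jacobi field $W_R$ with initial values $P_\alpha\zeta(y/R)$.

On the initial cylinder, write $P_\alpha=P^0(y)+\langle x,P^1(y)\rangle$. Then
\[
W_R=W^0(y,t)+\langle x,W^1(y,t)\rangle,\qquad t=U_k(X),
\]
where $W^0,W^1$ solve the heat equation on $\R^k$ with values $P^0\zeta(y/R)$, $P^1\zeta(y/R)$ at $t=-\rho^2$. So $W_R$ is continuous across the axis, and by Proposition \ref{PropLin} the convergence is uniform on $B_{1/\eta}$. Finally, $W_R\to P_\alpha$ uniformly on $B_{1/\eta}$ as $R\to\infty$, uniformly for $|P|\leq1$. Taking first $R$ large and then $r$ small proves the proposition.
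\end{proof}

\section{Denseness of nondegenerate singularities}\label{SDense}

We prove Theorem \ref{ThmUnfold}. Translate $(p,T)$ to $(0,0)$, and rotate so that the tangent cylinder is $U_k$. Write $\gamma=\gamma_2$ and $\cP^\circ=\{P\in\cP_2:P(0)=0\}$, with the norm $\|\cdot\|_1$. Fix a bounded projection $\pi:C^0(\overline B_1)\to\cP^\circ$. The linear map $DP=\theta^{-\gamma}P(\theta\,\cdot)$ of $\cP^\circ$ has positive determinant, and $\|DP\|_1\ge8\|P\|_1$ by \eqref{EqTheta}.

\subsection{The shooting argument}
Fix $\eta>0$, small in terms of $\theta$ and $\pi$. Let $\eps'$ be given by Corollary \ref{CorPoly}(2) for this $\eta$ and $C_0=2\theta^{-3}$, and choose an integer $l'$ with $\theta^{-l'}\ge1/\eps'$. For $s\in\cP^\circ$ with $\|s\|_1\le2$, let $u_s$ be the arrival function of the flow starting from the graph of $\delta\iota(s)$. Put $r_i=\theta^ir_0$ and
\[
w_s^i(X)=\delta^{-1}\theta^{-i\gamma}\big(u_s-u_s(0)-u\big)(r_iX),\qquad\Phi_i(s)=\pi w_s^i .
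\]
By Proposition \ref{PropJets} and compactness in $s$, we can choose $r_0$ and $\iota$ so that, for all small $\delta$,
\begin{equation}\label{EqStart}
\|w_s^0-s\|_{\theta^{-l'}}\le\eta .
\end{equation}
We take $r_0$ so small that $\|r^{-2}u(r\,\cdot)-U_k\|_{1/\eps'}\le\eps'/2$ for $r\le r_0$. By (A1), the maps $\Phi_i$ are continuous.

\begin{lemma}\label{LmShoot}
Let $\delta$ be small. For every $i\ge0$ and every $P\in\cP^\circ$ with $\|P\|_1<1$, there is $s$ with $\Phi_i(s)=P$ and $\|w_s^l\|_1\le2$ for $0\le l\le i$.
\end{lemma}
\begin{proof}
Suppose that $\|\Phi_l(s)\|_1\le1$ for $0\le l\le i$. We claim that
\begin{equation}\label{EqStep}
\|w_s^l\|_1\le2\quad(-l'\le l\le i),\qquad\|w_s^{i+1}-D\Phi_i(s)\|_1\le C\eta ,
\end{equation}
where $C$ depends only on $\theta$ and $\pi$. For $l\le0$ the first bound follows from \eqref{EqStart} and \eqref{EqTheta}. Assume that it holds up to $i$. Then $\|w_s^i\|_\rho\le C_0\rho^\gamma$ for $1\le\rho\le1/\eps'$. Since $\gamma>2$ and $\delta$ is small, $u_s-u_s(0)$ is $\eps'$-close to $U_k$ at scale $r_i$. Corollary \ref{CorPoly}(2) and $w_s^i(0)=0$ give $\|w_s^i-\Phi_i(s)\|_1\le C\eta$, and the second bound follows. It implies
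\[
\|\Phi_{i+1}(s)-D\Phi_i(s)\|_1\le C\eta\le1,\qquad \|w_s^{i+1}\|_1\le\|\Phi_{i+1}(s)\|_1+C\eta .
\]
This continues the induction and proves \eqref{EqStep}.

Let $\Omega_i=\{s:\|\Phi_l(s)\|_1<1\text{ for }0\le l\le i\}$. By \eqref{EqStart}, its closure lies in $\{\|s\|_1<2\}$, and $\deg(\Phi_0,\Omega_0,0)=1$. On $\pr\Omega_i$ we have $\|\Phi_i\|_1=1$, because $\|\Phi_l\|_1=1$ with $l<i$ would force $\|\Phi_{l+1}\|_1\ge7$. So on $\pr\Omega_i$ the segment from $D\Phi_i$ to $\Phi_{i+1}$ avoids the closed unit ball. By excision and homotopy invariance,
\[
\deg(\Phi_{i+1},\Omega_{i+1},0)=\deg(\Phi_{i+1},\Omega_i,0)=\deg(D\Phi_i,\Omega_i,0)=\deg(\Phi_i,\Omega_i,0).
\]
Thus $\Phi_i$ has degree one on $\Omega_i$ over the whole open unit ball.
\end{proof}

\subsection{The perturbed singularity}
\begin{proof}[Proof of Theorem \ref{ThmUnfold}]
Choose coordinates adapted to $I\oplus E$. For the coordinate vectors $e_a\in E$ choose numbers $b_a\ne0$, exactly $k'-\ell$ of them positive, so small that
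\[
P=\frac12\sum_{e_a\in E}b_a\Big(y_a^2-\frac{|x|^2}m\Big)
\]
has $\|P\|_1<1$. Fix a small $\delta$, let $s_i$ be given by Lemma \ref{LmShoot}, and write $w^i=w^i_{s_i}$. Then $\|w^i\|_\rho\le C\rho^\gamma$ for $1\le\rho\le\theta^{-i}$. By Corollary \ref{CorPoly}(1), $w^i\to P$ locally uniformly, and smoothly on $\{x\ne0\}$. Put
\[
v_i=r_i^{-2}\big(u_{s_i}(r_i\,\cdot)-u_{s_i}(0)\big)=r_i^{-2}u(r_i\,\cdot)+\kappa_iw^i,\qquad\kappa_i=\delta\theta^{i\gamma}r_i^{-2},
\]
and $\tau_i=-2\log r_i$. As $\kappa_i$ is a constant times $r_i^{1/(2n)}$, we have $r_i^{3/4}\ll\kappa_i\ll1/\tau_i$ and $v_i\to U_k$. Let $A_i$ be the diagonal matrix with entries $-1/m$ on $\R^{m+1}$, $1/\tau_i$ on $I$, and $\kappa_ib_a$ on $E$. It has $k'$ positive eigenvalues. We claim that $A_i^{-1}\nabla v_i(X)\to X$ locally uniformly.

For the $x$-components this follows from $v_i\to U_k$ in $C^1_{\rm loc}$. Let $J_i$ be the $y_a$-component of $A_i^{-1}\nabla v_i$; it is a variation of $v_i$. By Proposition \ref{PropGrad} and the convergence of $w^i$, we have $J_i\to y_a$ on compact subsets of $\{x\ne0\}$. By Corollary \ref{CorPoly}(1), it remains to show that $\rho^{-\gamma_1}\|J_i\|_\rho$ is bounded for $1\le\rho\le\theta^{-i}$.

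Suppose not, and let $\rho_i$ maximize this quantity. The Hessian bound gives $\|J_i\|_\rho\le C\rho/\kappa_i$, so $\rho_ir_i\to0$. By Corollary \ref{CorPoly}(1), $J_i(\rho_i\,\cdot)/\|J_i\|_{\rho_i}$ subconverges locally uniformly to a nonzero affine function. On the other hand, $\rho_i^{-\gamma_1}J_i(\rho_i\,\cdot)$ is bounded on compact subsets of $\{x\ne0\}$. Indeed, by Proposition \ref{PropGrad} the contribution of $u$ to $J_i(\rho_i\,\cdot)$ is $O(\rho_i(1+\log\rho_i))$ if $e_a\in I$, and $O(\kappa_i^{-1}r_i^{3/4}\rho_i^{\gamma_1})$ if $e_a\in E$. By interior estimates the contribution of $w^i$ is $O(\rho_i^{\gamma-1})$, and $\gamma-1<\gamma_1$. So the affine limit vanishes on $\{x\ne0\}$. This contradiction proves the claim.

By Proposition \ref{PropMorse}, for large $i$ the flow starting from the graph of $\delta\iota(s_i)$ has a nondegenerate singular point of type $k'$ in $B_{r_i}$. As $\delta\to0$, the initial perturbation tends to zero in $C^\infty$, and $u_s\to u$ uniformly in $s$. Taking $\delta$ small and then $i$ large proves the theorem.
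\end{proof}

\section{Genericity in families}\label{SFam}

\subsection{A cone condition}
Fix $N$, types $k_\alpha$, coranks $j_\alpha$, and an integer $\tau_*$. Put $\ell_\alpha=k_\alpha-j_\alpha$. The axis and the degenerate subspace of a singular point form a flag $E\subset Y\subset\R^{n+1}$. These flags form a manifold of dimension
\[
n_\alpha=k_\alpha(n+1-k_\alpha)+j_\alpha\ell_\alpha .
\]
Cover it by finitely many charts, on each of which there is a smooth choice of orthogonal maps $R_{\mathcal F}$ taking a standard flag to the flag $\mathcal F$. Fix one chart for each $\alpha$.

Let $\cZ$ be the set of $z=(s,\xi,T,(p_\alpha,\mathcal F_\alpha)_{\alpha\le N})$ with the following properties. The time $T$ is admissible for the flow of $M_0^{s,\xi}$. The $(p_\alpha,T)$ are distinct singular points of this flow, with flags $\mathcal F_\alpha$. Finally, if $u$ is its arrival function, then each
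\[
u_z^\alpha(X)=u(p_\alpha+R_{\mathcal F_\alpha}X)-T
\]
is $\tau_*$-normal. We use the $\ell^1$-norm for $\xi$ and Euclidean norms for the other coordinates. Countably many such sets $\cZ$ account for all the parameters in Theorem \ref{ThmFamily}.

Let $\cQ^\alpha$ be the space $\cQ$ of the $\alpha$-th point, so that $\dim\cQ^\alpha=\ell_\alpha(\ell_\alpha+1)/2$. Since $\dim\cP^\alpha=n+2+k_\alpha(n+1-k_\alpha)+k_\alpha(k_\alpha+1)/2$, we have
\begin{equation}\label{EqCount}
D_0:=\sum_\alpha(\dim\cP^\alpha-\dim\cQ^\alpha)=c+1+\sum_\alpha(n+1+n_\alpha).
\end{equation}

\begin{lemma}\label{LmTrans}
For every $z_0\in\cZ$ there are integers $l,Q$ and a $D_0$-dimensional subspace $V$ of the span of the first $l$ coordinate directions of $\xi$ such that
\begin{equation}\label{EqTrans}
|z-z_0|\le Q\dist(z-z_0,V)\qquad\text{for all }z\in\cZ\text{ with }|z-z_0|<1/Q .
\end{equation}
\end{lemma}
\begin{proof}
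Let $M_t$ be the flow of $z_0$. For $z\in\cZ$ near $z_0$, the functions $u_z^\alpha$ are defined on a fixed ball. So they are $\eps$-close to $U_{k_\alpha}$ at all scales below some $\bar r$ independent of $z$.

Changing finitely many $\xi_l$ moves $M_0$ with a normal velocity in $\mathcal G=\langle\nu_s,\nu_{M_0}\rangle\operatorname{span}\{\phi_l\}$, where $\nu_{M_0}$ is the normal of $M_0$. The first factor does not vanish, so $\mathcal G$ is dense. Apply Proposition \ref{PropJets} with $\eta=\min(\theta^{l_0},1/8)$ to get $r_0<\bar r$ and $\iota$. The map $\iota$ is injective, and we lift it to a linear map into the span of the first $l$ directions of $\xi$, for some $l$. Take $\tau_1=\tau_1(\tau_*,r_0)$ from Proposition \ref{PropCone}, increased so that $t_1=T-e^{-\tau_1}$ is a regular time.

Consider a sequence $z_i\in\cZ$ with $(z_i-z_0)/\delta_i\to\iota(P)$ for some $P\in\cP$, where $\delta_i\to0$. The coordinates $s,T,p_\alpha,\mathcal F_\alpha$ change by $o(\delta_i)$, and the initial hypersurfaces satisfy $M_0^i\sim\delta_i\iota(P)$. Put $w_i^\alpha=u^\alpha_{z_i}-u^\alpha_{z_0}$, and let $Z_i^\alpha$ be the corresponding vector of low modes. By Proposition \ref{PropDense},
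\begin{equation}\label{EqLimitZ}
\delta_i^{-1}Z_i^\alpha(\tau_1)^{\cQ}\to\Psi_\alpha(P).
\end{equation}
Here $\Psi_\alpha:\cP\to\cQ^\alpha$ is the linear map, defined for every $P$, that converts $S_{t_1}\iota(P)$ into a variation of the graph function over the cylinder, multiplies by $\chi$, and projects onto $\cQ^\alpha$. The intersection of the kernels of the $\Psi_\alpha$ has dimension at least $D_0$. Let $V$ be the image under $\iota$ of a $D_0$-dimensional subspace of this intersection.

If \eqref{EqTrans} fails for every $Q$, there is a sequence as above with $P\ne0$ and $\Psi_\alpha(P)=0$ for all $\alpha$. Choose $\alpha$ with $\|P_\alpha\|_1=|P|$. By Proposition \ref{PropJets} and Lemma \ref{LmDom}(1), for large $i$ the variation $w_i^\alpha$ is $\gamma_2$-dominant at scale $r_0$, and $\|w_i^\alpha\|_{r_0}\ge\delta_i|P|/2$. So \eqref{EqDoubling} holds with $r_1=0$. By Lemma \ref{LmODE} and Proposition \ref{PropCone},
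\[
|Z_i^\alpha(\tau_1)^{\cQ}|\ge|Z_i^\alpha(\tau_1)|/\sqrt2\ge C^{-1}\delta_i ,
\]
with $C$ independent of $i$. This contradicts \eqref{EqLimitZ}.
\end{proof}

\subsection{Proof of the transversality theorem}
\begin{proof}[Proof of Theorem \ref{ThmFamily}]
Condition \eqref{EqTrans} persists under a small change of $V$ if $Q$ is increased, so we may take $V$ rational. Group the points of $\cZ$ according to $(l,V,Q)$, and divide each group into countably many sets of diameter less than $1/Q$. Taking closures, we cover $\cZ$ by countably many compact sets $\mathcal A$, on each of which
\[
|z-z'|\le Q\dist(z-z',V)\qquad(z,z'\in\mathcal A).
\]

Fix one $\mathcal A$, and fix $(\xi_{l+1},\xi_{l+2},\dots)$. The corresponding slice of $\mathcal A$ lies in a Euclidean space of dimension $d+l+1+\sum_\alpha(n+1+n_\alpha)$. It is a Lipschitz graph over a bounded subset of $V^\perp$, and $\dim V^\perp=d+l-c$ by \eqref{EqCount}. So the slice has finite $\cH^{d+l-c}$-measure.

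Let $\mathcal A_\xi$ denote the fiber of $\mathcal A$ over $\xi$. If $c>d$, the projection of the slice to the coordinates $(\xi_1,\dots,\xi_l)$ is a null set. If $c\le d$, Eilenberg's inequality \cite[2.10.25]{Fe} shows that $\cH^{d-c}(\mathcal A_\xi)<\infty$ for almost every $(\xi_1,\dots,\xi_l)$. Since $\mathcal A$ is compact, the set $\{\xi:\mathcal A_\xi\ne\emptyset\}$ and the function $\xi\mapsto\cH^{d-c}(\mathcal A_\xi)$ are Borel. By Fubini's theorem, for almost every $\xi\in\Xi$ the fiber $\mathcal A_\xi$ is empty if $c>d$, and has finite $\cH^{d-c}$-measure if $c\le d$. The same is true of its projection to the coordinate $s$. There are countably many sets $\mathcal A$ in all, and the theorem follows.
\end{proof}

\subsection{Applications}
\begin{proof}[Proof of Corollary \ref{CorFamily}]
By (A1) and compactness, all the perturbed flows have only cylindrical singularities when the $\eps_l$ are small. The singular set of a flow is compact, and its nondegenerate points are isolated. So either the flow has finitely many singular points, all nondegenerate, or it has a first degenerate time, which is admissible.

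Assertion (1) is now Theorem \ref{ThmFamily} with $N=1$ and $j_1\ge1$. For (2), note that $c\ge2$ if a degenerate point has corank at least two or is accompanied by another singular point. For (3), note that $c>d$ if $N\ge d+2$.

To see that (1) is optimal, join a round sphere to a two-convex dumbbell with a thin neck by a path of two-convex hypersurfaces \cite{BHH}. Use $s_1$ as the parameter of the path, and let $F_s$ be independent of $s_2,\dots,s_d$. After any small perturbation, the flow has one singular point when $s_1=0$ and at least two when $s_1=1$. Among flows with only nondegenerate singularities, the number of singular points is locally constant. This follows from \cite{Hu} for spherical points and from the stability theorem \cite[Theorem 4]{DHS}, which is credited there to \cite{SWX}, for the others. So every segment in the $s_1$-direction contains a flow with a degenerate singularity. The exceptional set therefore projects onto $[0,1]^{d-1}$, and has positive $\cH^{d-1}$-measure.
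\end{proof}

\end{document}
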